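# Stealthy Monte Carlo: random designs on manifolds and mixing point processes with a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed connected $d$-dimensional Riemannian manifold we construct $N$ random points whose plain average has three properties. It is unbiased, it is almost surely exact up to frequency $cN^{1/d}$, and on all higher frequencies its variance is at most a constant times that of independent sampling. One equal-weight rule therefore attains the optimal mean square error $N^{-1-2s/d}$ on every Sobolev space $H^s$. The determinantal estimator of Bardenet and Hardy cannot do this for any $s>1$, whatever its projection kernel.

In $\mathbb R^d$, $d\ge2$, the same construction gives an isotropic, mixing point process whose structure factor is bounded and vanishes near the origin. This settles the existence problem for disordered stealthy hyperuniform point processes.

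## 1. Introduction

Bardenet and Hardy [BH] sought a stochastic counterpart of Gaussian quadrature: random nodes, in any dimension, whose dependence makes a simple unbiased estimator converge faster than classical Monte Carlo. Their determinantal point processes (DPPs) achieve this, but give up the exactness of Gaussian quadrature and its ability to exploit higher smoothness. The underlying question is how far a random point process can suppress fluctuations. We answer it, up to constants, on compact manifolds and in Euclidean space.

### 1.1 Best previous results

**Repulsive nodes.** The mean square error (MSE) in [BH] is of order $N^{-1-1/d}$ for $C^1$ integrands. DPPs with MSE $N^{-1-2/d}$ are known on complex and symplectic manifolds [LB, Ko]. Gupta, Tran and Ghosh [GTG] obtain $N^{-1-2s/d}$ on Riemannian manifolds for $0<s\le1$. No randomized algorithm beats the order $N^{-1-2s/d}$ on the unit ball of $H^s$ [Ba, No].

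**Weights and lattices.** For $s>1$ the optimal order is classically reached with control variates, at the cost of signed weights. On the cube, randomized Frolov lattices reach it for all orders of smoothness at once [KN, Ul]. The Ermakov–Zolotukhin rule has DPP nodes and signed weights. It is exact on an $N$-dimensional space, and its variance is the squared distance to that space, with no factor $1/N$ [GBV]. On the sphere, $O(t^d\log t)$ independent nodes carry nearly equal weights that are exact to degree $t$, with high probability [NSU].

**Designs.** Equal-weight rules exact up to frequency $t$ exist with the optimal number $O(t^d)$ of nodes. This is due to Bondarenko, Radchenko and Viazovska on spheres [BRV], and to Gariboldi and Gigante on manifolds [GG]. These deterministic rules have squared worst-case error of order $N^{-2s/d}$, for $s>d/2$.

**Stealthy processes.** A stationary point process is *stealthy* if its spectral measure vanishes near the origin. Disordered stealthy configurations have been simulated extensively in physics [TZS], and stealthy processes are known to be very rigid [GL]. Whether a disordered one exists, for instance an isotropic and mixing one, is Question 5.2 of Lachièze-Rey [LR].

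Lotz and Klatt [LK] construct isotropic processes whose spectrum vanishes to any finite order, but without a gap. Björklund [Bj] constructs stealthy processes with a continuous spectral component. These are induced from lattices, and he records that even the existence of a weakly mixing example is open for $d\ge2$. He also proves that none exists for $d=1$.

### 1.2 New results

Let $M_0$ be a closed connected smooth Riemannian manifold of dimension $d\ge1$, with normalized volume $\mu$. Let $\Pi_t$ be the span of the Laplace eigenfunctions with eigenvalue at most $t^2$. Every smooth positive probability density is the volume of some metric, so such target measures are included.

**Theorem 1 (random designs).** *There is $C=C(M_0)$ such that, for every $t\ge1$ and every integer $N\ge Ct^d$, there are distinct random points $X_1,\dots,X_N$ for which $I_N(f)=\frac1N\sum_i f(X_i)$ has the following properties.*

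1. *Each $X_i$ has law $\mu$, so $I_N$ is unbiased.*
2. *Almost surely, $I_N(p)=\mu(p)$ for all $p\in\Pi_t$.*
3. *For every $f\in L^2(\mu)$,*
$$\operatorname{Var}I_N(f)\le \frac CN\,\min_{p\in\Pi_t}\|f-p\|_{L^2(\mu)}^2 .$$
4. *For every $f\in C^1$ and $u>0$, with probability at least $1-2e^{-u^2}$,*
$$|I_N(f)-\mu(f)|\le C\,u\,N^{-1/2-1/d}\min_{p\in\Pi_t}\|\nabla(f-p)\|_\infty .$$

Take $t=(N/C)^{1/d}$. The $L^2$ distance from $f$ to $\Pi_t$ is at most $t^{-s}\|f\|_{H^s}$, so the same nodes satisfy
$$\mathbb E|I_N(f)-\mu(f)|^2\le C_s\,N^{-1-2s/d}\|f\|_{H^s}^2\qquad\text{for every }s\ge0 .$$
This is the optimal order. Property 2 alone contains the existence theorems of [BRV, GG], which we do not use.

For a point process $\Xi$, write $\Xi(f)=\sum_{x\in\Xi}f(x)$.

**Theorem 2 (disordered stealthy processes).** *For every $d\ge2$ there is a simple point process $\Xi$ of intensity one on $\mathbb R^d$ that is invariant in law under all isometries and mixing under translations, and such that*
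$$\operatorname{Var}\Xi(f)=(2\pi)^{-d}\int|\hat f(\xi)|^2S(\xi)\,d\xi$$
*for all Schwartz functions $f$, where*
$$0\le S\le C_d,\qquad S(\xi)=0\ \text{ for }|\xi|<c_d,$$
*with $c_d>0$. The process is an isometry-equivariant measurable function of a sequence of independent marked Poisson processes.*

Thus $\Xi$ has a spectral gap, as a lattice does, but it has no Bragg peaks and no singular spectrum of any kind.

The next statement shows why we leave the determinantal class. Suppose an $N$-point process on $M_0$ has correlation functions $\rho>0$ and $\rho_2$ with respect to $\mu$. The estimator of [BH] is $J(f)=\sum_i f(X_i)/\rho(X_i)$.

**Proposition 3.** *There are smooth functions $f_0,\dots,f_n$ and $c>0$, depending only on $M_0$, such that*
$$\max_l\operatorname{Var}J(f_l)\ge cN^{-1-2/d}$$
*whenever $\rho_2(x,y)\le\rho(x)\rho(y)$. This covers every DPP whose kernel is an orthogonal projection of rank $N$ with positive diagonal.*

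Our constants are not optimized. We prove Gaussian tail bounds, but claim neither a central limit theorem nor a bound on sampling time.

### 1.3 The idea

We start with independent local samples. A fixed fraction of the points, the *correctors*, are then moved so as to cancel all low frequencies exactly. The displacements are given by a contraction, and each depends only weakly on any single random input. Since each corrector also carries its own smooth noise, this yields a variance bound for arbitrary $L^2$ integrands.

Moving the correctors creates a bias. We remove it exactly by changing the laws of some other points. That change affects the correctors in turn, and a second contraction closes the loop.

Several ingredients are borrowed. Opening a spectral gap by a fixed-point perturbation of $\mathbb Z$ goes back to Kargaev; see [KL]. Lemma 6 follows the iterative method of irregular sampling [FG]. Lemma 4 adapts a construction of one-ended forests from [CGMT]. Rounding along such forests, antithetic pairs, and the Knothe–Rosenblatt map are standard devices.

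## 2. Setting and local splittings

Both theorems come from one construction on a space $M$ with volume measure $dx$. It involves a small parameter $\varepsilon\in(0,1)$, which is fixed last.

* **Euclidean case.** $M=\mathbb R^d$ with $d\ge2$. The space $V$ consists of the real Schwartz functions with Fourier support in $\{|\xi|\le\varepsilon\}$.
* **Compact case.** $M$ is $M_0$ with distances multiplied by $R$, where $\varepsilon R\ge R_0$ and the volume $m$ of $M$ is an integer. The space $V=\Pi_{\varepsilon R}$ is spanned by the eigenfunctions on $M$ with eigenvalue at most $\varepsilon^2$.

We take $R_0=R_0(M_0)$ so large that every exponential map of $M$, restricted to the ball of radius $2/\varepsilon$, is a 2-Lipschitz diffeomorphism onto its image with Jacobian in $[1/2,2]$. Multiplying distances on $M$ by $\varepsilon$ gives a space of uniformly bounded geometry. All balls of radius $r$ in $M$ have volume at most $Cr^d$.

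Constants $C$ depend only on $M_0$, or on $d$ in the Euclidean case. They never depend on $\varepsilon$ or $R$.

### 2.1 Skeletons

Fix $r_0=r_0(d)$ such that, for small $\varepsilon$, balls of radius $r_0/2$ have volume at least one. An *$r$-net* is an $r$-separated set that comes within distance $2r$ of every point. Join two points of an $r_0$-net if their distance is at most $5r_0$. Following geodesics shows that this graph is connected, with graph distance at most $C(1+\operatorname{dist})$.

A *skeleton* consists of an $r_0$-net $\mathcal N$, an orthonormal frame at each of its points, and a choice of a neighbouring *parent* for each point. We require that there are no cycles and that each point has finitely many descendants. In the compact case one point, the root, has no parent, and any rooted spanning tree will do.

**Lemma 4.** *In $\mathbb R^d$, $d\ge2$, there is a skeleton that is an isometry-equivariant measurable function of countably many independent unit-rate Poisson processes. Its points belong to these processes.*

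*Proof.* We first build an $r$-net from a sequence of independent Poisson processes. In round $n$, accept each point of the $n$th process that is at distance at least $r$ from the other points of that process and from all previously accepted points. Almost surely, each ball of radius $r/2$ with rational centre contains, in some round, a point that is $r$-isolated in its own process. That point is accepted or lies within $r$ of an accepted point. So the result is an $r$-net.

Let $\mathcal N_0=\mathcal N$ be such an $r_0$-net. For $n\ge1$, take an independent $2^nr_0$-net, move each of its points to the nearest point of $\mathcal N$, and call the result $\mathcal N_n$.

For $a\in\mathcal N\setminus\mathcal N_{n+1}$, consider the neighbours of $a$ that are closer to $\mathcal N_{n+1}$ in graph distance. Let $\pi_n(a)$ be the one nearest to $a$ in Euclidean distance. Almost surely there are no ties. Let $P_n\supset\mathcal N_n$ be the union of the $\pi_n$-paths that start in $\mathcal N_n$ and stop on reaching $\mathcal N_{n+1}$.

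Each path has at most $C2^n$ points, and a bounded number of paths meet any ball of radius $2^n$. By stationarity, the expected number of points of $P_n$ in a unit ball is at most $C2^{n(1-d)}$. This is summable because $d\ge2$. Hence the level
$$\ell(a)=\max\{n:a\in P_n\}$$
is almost surely finite for all $a\in\mathcal N$.

Since $a\notin\mathcal N_{\ell(a)+1}$, we may define the parent of $a$ to be $\pi_{\ell(a)}(a)$, which lies in $P_{\ell(a)}$. Along a chain of parents the level never decreases, and it equals $n$ for at most $C2^n$ steps. So there are no cycles, and all descendants of $a$ lie within distance $C2^{\ell(a)}$ of $a$.

For the frame at $a$, apply Gram–Schmidt to the vectors from $a$ to the $d$ nearest points of one more Poisson process. ∎

From now until Section 6 the skeleton is fixed and treated as deterministic.

### 2.2 Splittings

**Lemma 5.** *Let $dx\le\lambda\le\Lambda\,dx$ be a measure, with integer total mass in the compact case. The skeleton determines a splitting $\lambda=\sum_i\nu_i$ into probability measures, with $\nu_i$ supported within distance $7r_0$ of a centre $x_i\in\mathcal N$. Centres may repeat, and*
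$$\#\{i:x_i\in B(x,r)\}\le C\Lambda r^d\qquad(r\ge1).\tag{1}$$

*Proof.* Each Voronoi cell of $\mathcal N$ has $\lambda$-mass at least one. Let $s_a$ be the total mass of the cells of $a$ and its descendants. Each point $a$ starts with the restriction of $\lambda$ to its cell. It passes to its parent the multiple of this restriction that has mass $s_a-\lfloor s_a\rfloor$. At a root this mass is zero.

Afterwards $a$ holds a positive measure supported within $7r_0$ of $a$. Its mass is the integer
$$\lfloor s_a\rfloor-\sum_{b\text{ child of }a}\lfloor s_b\rfloor.$$
Divide it into that many identical probability measures. The count in (1) is at most $\lambda(B(x,r+7r_0))$. ∎

We measure locality by the weight
$$\kappa(x,y)=\varepsilon^d\,(1+\varepsilon\operatorname{dist}(x,y))^{-d-1}\le\varepsilon^d .$$
It changes by a bounded factor when an argument moves by at most $1/\varepsilon$. For any family satisfying (1) with bounded $\Lambda$,
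$$\sum_i\kappa(x,x_i)\le C,\qquad \sum_i\kappa(x,x_i)\kappa(x_i,y)\le C\kappa(x,y).\tag{2}$$
The first bound follows by summing over dyadic shells. The second follows from the first, because each $x_i$ is at distance at least $\operatorname{dist}(x,y)/2$ from $x$ or from $y$. The same bounds hold with integrals in place of sums.

Apply Lemma 5 to $dx$ itself. This gives $dx=\sum_j\tau_j$, with centres $c_j$. Put $\kappa_{kj}=\kappa(c_k,c_j)$. We identify the tangent space at $c_j$ with $\mathbb R^d$ through its frame, and write $e_j=\exp_{c_j}$.

## 3. Three analytic lemmas

**Lemma 6 (local sampling formula).** *For small $\varepsilon$ there are $\mathbb R^d$-valued one-forms $\beta_k$ such that*
$$dp=\sum_k\langle\nabla p(c_k),\beta_k\rangle\quad(p\in V),\qquad |\nabla^a\beta_k(x)|\le C\varepsilon^a\kappa(x,c_k)\quad(0\le a\le3).$$

*Proof.* Fix $\psi\in C_c^\infty(\mathbb R)$ equal to one on $[0,1]$. Let $\Psi=\psi(\Delta_1/\varepsilon^2)$, where $\Delta_1$ is the Hodge Laplacian on one-forms. Its kernel satisfies the standard estimate
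$$|\nabla_x^a\nabla_y^b\Psi(x,y)|\le C_{a,b}\,\varepsilon^{a+b}\kappa(x,y).\tag{3}$$

In $\mathbb R^d$ this is the decay of a Schwartz function. On manifolds it is the finite propagation speed estimate of [CGT], whose proof we recall. Rescale to $\varepsilon=1$, where the geometry is uniformly bounded. The even functions $s^{2n}\psi(s^2)$ have rapidly decreasing Fourier transforms. Finite propagation speed then shows that $\Delta_1^n\psi(\Delta_1)$ has $L^2$ norm $O_n((1+r)^{-d-1})$ between unit balls at distance $r$. Interior elliptic estimates in each variable give (3).

Define
$$T\alpha(x)=\sum_k\Psi(x,c_k)\alpha(c_k),\qquad \Theta=\Psi^2-T\Psi .$$
The kernel of $\Theta$ is
$$\Theta(x,y)=\sum_k\int\big[\Psi(x,z)\Psi(z,y)-\Psi(x,c_k)\Psi(c_k,y)\big]\,\tau_k(dz).$$
The mean value theorem in $z$, together with (2) and (3), gives
$$|\nabla_x^a\Theta(x,y)|\le C\varepsilon^{a+1}\kappa(x,y)\qquad(0\le a\le3).$$
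In particular, $\Theta$ has norm at most $C\varepsilon$ on bounded forms.

Let $p\in V$. The Laplacian commutes with $d$, so $\Psi\,dp=dp$. Hence $dp=T\,dp+\Theta\,dp$, and therefore $dp=\sum_{n\ge0}\Theta^nT\,dp$. Set
$$\beta_k(x)=\sum_{n\ge0}(\Theta^n\Psi)(x,c_k).$$
By (2), the $a$th derivative of the $n$th term is at most $C(C\varepsilon)^n\varepsilon^a\kappa(x,c_k)$. ∎

Integrating $\beta_k$ along the geodesic from $c_j$ to $e_j(u)$ gives, for $|u|\le1/\varepsilon$ and $p\in V$,
$$p(e_j(u))-p(c_j)=\sum_k\langle\nabla p(c_k),g_{kj}(u)\rangle,\qquad g_{kj}(u)=\int_0^1(e_j^*\beta_k)_{su}(u)\,ds.\tag{4}$$
By scaling and bounded geometry, the $a$th derivatives of $e_j^*\beta_k$ are $O(\varepsilon^a\kappa_{kj})$. We can therefore write $g_{kj}(u)=L_{kj}u+r_{kj}(u)$, where $L_{kj}$ is linear and
$$|L_{kj}|\le C\kappa_{kj},\qquad r_{kj}(0)=0,\quad Dr_{kj}(0)=0,\qquad |D^2r_{kj}|+|D^3r_{kj}|\le C\varepsilon\kappa_{kj}.\tag{5}$$
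Evaluating the formula of Lemma 6 at $c_j$ gives
$$\langle\nabla p(c_j),z\rangle=\sum_k\langle\nabla p(c_k),L_{kj}z\rangle\qquad(z\in\mathbb R^d).\tag{6}$$

**Lemma 7 (perturbed densities).** *Let $W$ have a bounded Lipschitz density $q$ on $\mathbb R^n$. Consider bounded $C^2$ maps $\varphi:\mathbb R^n\to\mathbb R^n$ with $|D\varphi|\le1/2$ and $|D^2\varphi|\le1$. The density $q_\varphi$ of $W+\varphi(W)$ is bounded by $C_q$ and is $C_q$-Lipschitz. For two such maps,*
$$\|q_\varphi-q_{\tilde\varphi}\|_\infty\le C_q\|\varphi-\tilde\varphi\|_{C^1}.$$

*Proof.* The map $\Phi=\mathrm{id}+\varphi$ is a diffeomorphism with 2-Lipschitz inverse, and $\det D\Phi\ge2^{-n}$. We have
$$q_\varphi=(q/\det D\Phi)\circ\Phi^{-1}.$$
The function $q/\det D\Phi$ is bounded and Lipschitz, uniformly in $\varphi$. Replacing $\varphi$ by $\tilde\varphi$ changes it by $O(\|D\varphi-D\tilde\varphi\|_\infty)$, and changes $\Phi^{-1}$ by at most $2\|\varphi-\tilde\varphi\|_\infty$. ∎

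Fix a smooth even probability density $q$ supported in the unit ball of $\mathbb R^d$. For $A\ge1$, let $Q=[-A,A]^d$ and let $\theta$ be the uniform density on $Q$. For $0<\delta\le\frac12(2A)^{-d}$, let $\mathcal H$ be the set of functions $\eta$ on $Q$ with
$$\int_Q\eta=0,\qquad\|\eta\|_\infty\le\delta,\qquad\operatorname{Lip}\eta\le2C_q .$$
This set is complete in the uniform norm.

**Lemma 8 (transport).** *For $\eta\in\mathcal H$ there is a map $T_\eta:Q\to Q$ that sends the density $\theta$ to $\theta-\eta$, with $T_0=\mathrm{id}$ and*
$$\|T_\eta-T_{\tilde\eta}\|_\infty\le C_A\|\eta-\tilde\eta\|_\infty .$$
*The first coordinate of $T_\eta u$ is an increasing function of $u_1$ alone.*

*Proof.* Let $H_s(\,\cdot\mid z_1,\dots,z_{s-1})$ be the conditional distribution function of the $s$th coordinate under $\theta-\eta$. Define $z=T_\eta u$ one coordinate at a time by
$$H_s(z_s\mid z_1,\dots,z_{s-1})=\frac{u_s+A}{2A}.$$
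This map has the required image law. The density $\theta-\eta$ is Lipschitz and lies between $\theta/2$ and $3\theta/2$. So $H_s$ is $C_A$-Lipschitz in $\eta$ and in the conditioning variables, while its derivative in $z_s$ is at least $1/(6A)$. The estimate follows by induction on $s$. ∎

## 4. The construction

We will choose $A$, then $\delta$, then $\varepsilon$. Until $A$ is chosen, only constants written $C_A$ may depend on it. We always assume $\varepsilon A\sqrt d\le1$.

### 4.1 The points

The measure $\lambda_0=\sum_j(e_j)_*(q+2\theta)$ has density at most a constant $C_1$ that is **independent of $A$**. Indeed, $\theta\le(2A)^{-d}$, and by (1) each point lies in at most $CA^d$ of the sets $e_j(Q)$.

Take $\Lambda\in[C_1+1,C_1+2]$, with $\Lambda m$ an integer in the compact case. By Lemma 5, split
$$\Lambda\,dx-\lambda_0=\sum_i\nu_i,\tag{7}$$
with centres $x_i$.

The *inputs* are independent random variables
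$$Y_i\sim\nu_i,\qquad U_j\sim\theta,\qquad w_j\sim q .$$
We say that $Y_i$ is located at $x_i$, and that $U_j$ and $w_j$ are located at $c_j$.

Given a deterministic family $\eta=(\eta_j)$ of elements of $\mathcal H$, the configuration $\Xi$ consists of

* the *fillers* $Y_i$;
* the *pairs* $e_j(T_{\eta_j}U_j)$ and $e_j(-U_j)$;
* the *correctors* $Z_j=e_j(w_j+v_j)$.

The displacements $v_j$ are defined next. In the compact case there are $m$ correctors, $m$ pairs and $\Lambda m-3m$ fillers, so $\Lambda m$ points in all.

### 4.2 Cancelling the low frequencies

Write $X^\circ=X-\mathbb EX$. Let $h_{ki}(y)$ be the integral of $\beta_k$ along the geodesic from $x_i$ to $y$. Put
$$F_k=\sum_i h_{ki}(Y_i)^\circ+\sum_j\big[g_{kj}(T_{\eta_j}U_j)+g_{kj}(-U_j)\big]^\circ .\tag{8}$$
Let $\Xi'$ consist of the fillers and the pairs. Lemma 6 and (4) give
$$\Xi'(p)^\circ=\sum_k\langle\nabla p(c_k),F_k\rangle\qquad(p\in V).\tag{9}$$
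In the Euclidean case, all such sums converge absolutely by (1), (2) and the decay of $p$.

The $i$th filler term in (8) is at most $C\kappa(c_k,x_i)$. In the $j$th pair term, the linear parts add up to $L_{kj}(T_{\eta_j}U_j-U_j)$. By (5) and Lemma 8, this pair term is at most $C_A(\delta+\varepsilon)\kappa_{kj}$. We impose
$$C_A(\delta+\varepsilon)\le1.\tag{10}$$
Then $\|F\|_\infty\le C_2$, with $C_2$ independent of $A$. Here sequences of vectors carry the norm $\|F\|_\infty=\sup_k|F_k|$.

Write $(Lw)_k=\sum_jL_{kj}w_j$. There is a constant $C_3$, also independent of $A$, such that $\|F+Lw\|_\infty\le C_3$ whenever $\|F\|_\infty\le C_2$ and $\|w\|_\infty\le2$.

**Now fix $A=C_3+3$.** Then fix $\delta$ so that (10) holds for all small $\varepsilon$. From here on, constants may depend on $A$.

Put $r(u)_k=\sum_jr_{kj}(u_j)$ and $\bar r=\mathbb E\,r(w)$. We define $v$ by the equation
$$v=-F-Lw-r(w+v)+\bar r.\tag{11}$$
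By (2) and (5), both $r$ and its derivative have norm $O(\varepsilon)$ on $\{\|u\|_\infty\le A\}$. For small $\varepsilon$, the right side of (11) is therefore a contraction of the ball $\{\|v\|_\infty\le C_3+1\}$.

This defines $v=v(w,F)$ for all $\|w\|_\infty\le2$ and $\|F\|_\infty\le C_2$. It satisfies
$$w_j+v_j\in Q,\qquad \|v+F+Lw\|_\infty\le C\varepsilon.\tag{12}$$

Let $p\in V$. Using (4) and $\mathbb Ew_j=0$, then (6), then (11), we find
$$\begin{aligned}
\sum_j\big[p(Z_j)-\mathbb E\,p(e_j(w_j))\big]
&=\sum_k\big\langle\nabla p(c_k),\,(Lw+Lv+r(w+v)-\bar r)_k\big\rangle\\
&=\sum_k\big\langle\nabla p(c_k),\,(Lw+v+r(w+v)-\bar r)_k\big\rangle\\
&=-\sum_k\langle\nabla p(c_k),F_k\rangle .
\end{aligned}$$
Adding (9), we conclude that, for every choice of $\eta$,
$$\Xi(p)\text{ does not depend on the values of the inputs, for all }p\in V.\tag{13}$$

### 4.3 Each input has a small influence

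It is convenient to define $v$ for all values of the $w_j$. Fix a smooth map $\chi:\mathbb R^d\to\mathbb R^d$ that is the identity on the unit ball, vanishes outside the ball of radius 2, and satisfies $|\chi|\le2$. Replace each argument $w_j$ of $v$ by $\chi(w_j)$. This changes nothing on the support of $q$.

Write $\partial_j$ for the derivative in $w_j$. Write $\|\cdot\|_{C^1(w_k)}$ for the $C^1$ norm in $w_k\in\mathbb R^d$, with all other variables frozen.

**Lemma 9.** *For small $\varepsilon$, the following hold.*

*(a) For all $j,k,l$, we have $|\partial_jv_k|+|\partial_j\partial_lv_k|\le C\kappa_{kj}$.*

*(b) If $\|F\|_\infty,\|\tilde F\|_\infty\le C_2$, then*
$$\|v_k(w,F)-v_k(w,\tilde F)\|_{C^1(w_k)}\le|F_k-\tilde F_k|+C\sum_j\kappa_{kj}|F_j-\tilde F_j| .$$

*(c) Changing one input located at $x$ changes $v_k$ and $\partial_kv_k$ by at most $C\kappa(c_k,x)$.*

*Proof.* First omit the cutoff. By (5), $r$ is a $C^2$ map between spaces of bounded sequences. The entries of $Dr$ are $O(\varepsilon\kappa_{kj})$. By the Neumann series and (2), so are the entries of $(I+Dr)^{-1}-I$. The implicit function theorem shows that $v$ is $C^2$ in $(w,F)$.

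Differentiate (11) in a direction $(\dot w,\dot F)$, and put $s_j=|\dot w_j|+|\dot F_j|$. We get
$$(I+Dr)\dot v=-\dot F-L\dot w-Dr\,\dot w,$$
and hence
$$|\dot v_k|\le|\dot F_k|+C\sum_j\kappa_{kj}s_j.\tag{14}$$
Differentiate again, in a direction $(w',F')$ of norm at most one. We get
$$(I+Dr)\dot v'=-D^2r\,[\dot w+\dot v,\;w'+v'].$$
By (14), $\|w'+v'\|_\infty\le C$. Then (2), (5) and (14) give
$$|\dot v'_k|\le C\varepsilon\sum_j\kappa_{kj}s_j.\tag{15}$$

Part (a) follows from (14), (15) and the chain rule. Part (b) follows by integrating (14) and (15) along the segment from $F$ to $\tilde F$.

For an input $w_j$, part (c) follows from (a), since $\chi$ has compact support. Any other input located at $x$ changes each $F_l$ by at most $C\kappa(c_l,x)$, so (c) follows from (b) and (2). ∎

Since $\kappa\le\varepsilon^d$, part (a) allows us to apply Lemma 7 to the maps $w_j\mapsto v_j$ and $(w_j,w_k)\mapsto(v_j,v_k)$, with the other inputs frozen. Note that $F$ does not involve $w$.

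### 4.4 Removing the bias

Let $\sigma_j^\eta$ be the density of $w_j+v_j$, and define
$$\Gamma(\eta)_j=\sigma_j^\eta-q .$$
We give families $\eta$ the norm $\|\eta\|=\sup_j\|\eta_j\|_\infty$.

**Lemma 10.** *For small $\varepsilon$, $\Gamma$ is a contraction of the set of families of elements of $\mathcal H$.*

*Proof.* By (12), $\Gamma(\eta)_j$ is supported in $Q$, and it has integral zero. Condition on all inputs except $w_j$, apply Lemma 7, and average. This shows that $\Gamma(\eta)_j$ is $2C_q$-Lipschitz. With Lemma 9(a) and (c), it also shows that
$$\|\Gamma(\eta)_j\|_\infty\le C\,\mathbb E\|v_j\|_{C^1(w_j)}\le C(\mathbb E|v_j|+\varepsilon^d).$$

The vector $(F+Lw)_j$ is a sum of independent centred terms, one for each input. The term of an input located at $x$ is at most $C\kappa(c_j,x)$. By (2) and $\kappa\le\varepsilon^d$,
$$\mathbb E|(F+Lw)_j|^2\le C\varepsilon^d .$$
Together with (12), this gives $\|\Gamma(\eta)\|\le C\varepsilon^{1/2}$, which is at most $\delta$ for small $\varepsilon$. So $\Gamma$ maps the set into itself.

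Now run the construction for $\eta$ and $\tilde\eta$ with the same inputs. Then
$$F_k-\tilde F_k=\sum_j\big[g_{kj}(T_{\eta_j}U_j)-g_{kj}(T_{\tilde\eta_j}U_j)\big]^\circ .$$
These terms are independent and centred. By (5) and Lemma 8, the $j$th is at most $C\kappa_{kj}\|\eta-\tilde\eta\|$. Hence
$$\mathbb E|F_k-\tilde F_k|\le C\varepsilon^{d/2}\|\eta-\tilde\eta\| .$$
Lemmas 7 and 9(b) now give $\|\Gamma(\eta)-\Gamma(\tilde\eta)\|\le C\varepsilon^{d/2}\|\eta-\tilde\eta\|$. ∎

**Fix $\varepsilon$** small enough for all the preceding statements, and let $\eta=\lim_n\Gamma^n(0)$ be the fixed point.

In the chart $e_j$, the $j$th pair and the $j$th corrector have densities $\theta-\eta_j$, $\theta$ and $q+\eta_j$. These add up to $q+2\theta$. By (7),
$$\mathbb E\,\Xi=\Lambda\,dx.\tag{16}$$
A constant equals its expectation, so (13) becomes
$$\Xi(p)=\Lambda\int p\,dx\qquad\text{for all }p\in V.\tag{17}$$

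The points of $\Xi$ are almost surely distinct:

* Points of $\Xi'$ that come from different inputs are independent and have densities.
* The two points of a pair can coincide for at most one value of the first coordinate of $U_j$, by Lemma 8.
* Given $\Xi'$, each corrector has a density, and any two correctors have a joint density, by Lemma 7.

## 5. The variance bound

**Proposition 11.** *For every $f\in L^1(M)\cap L^2(M)$,*
$$\operatorname{Var}\Xi(f)\le C\int f^2dx .$$

*Proof.* By truncation, (16) and Fatou's lemma, we may assume that $f$ is bounded and has compact support.

The fillers and pairs form independent groups of at most two points, with total intensity at most $\Lambda\,dx$. Therefore $\operatorname{Var}\Xi'(f)\le2\Lambda\int f^2$. Similarly, $\sum_j\operatorname{Var}f(Z_j)\le\Lambda\int f^2$. It remains to bound the covariances between correctors.

Let $f_j=f\circ e_j$ on $Q$, and $f_j=0$ elsewhere. We claim that, for $j\ne k$,
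$$|\operatorname{Cov}(f(Z_j),f(Z_k))|\le C\kappa_{jk}\|f_j\|_1\|f_k\|_1.\tag{18}$$

Let $\omega$ denote all inputs other than $a=w_j$ and $b=w_k$. For fixed $\omega$, compare the two maps
$$\varphi(a,b)=\big(v_j(a,b),\,v_k(a,b)\big),\qquad\tilde\varphi(a,b)=\big(v_j(a,0),\,v_k(0,b)\big).$$
By Lemma 9(a) and (c), $\|\varphi-\tilde\varphi\|_{C^1}\le C\kappa_{jk}$. The two components of $(a,b)+\tilde\varphi(a,b)$ are independent given $\omega$. Set
$$m_j(\omega)=\int f_j\big(a+v_j(a,0)\big)q(a)\,da,\qquad m_k(\omega)=\int f_k\big(b+v_k(0,b)\big)q(b)\,db .$$
Lemma 7, applied to $q\otimes q$, gives
$$\big|\mathbb E[f(Z_j)f(Z_k)\mid\omega]-m_jm_k\big|\le C\kappa_{jk}\|f_j\|_1\|f_k\|_1 .$$
Applied to $q$, it gives
$$|m_j|\le C\|f_j\|_1,\qquad\big|\mathbb E[f(Z_j)\mid\omega]-m_j\big|\le C\kappa_{jk}\|f_j\|_1,$$
and likewise for $k$. So it suffices to prove the bound (18) for $\operatorname{Cov}(m_j,m_k)$.

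By Lemmas 7 and 9(c), changing one input located at $x$ changes $m_j$ by at most $C\kappa(c_j,x)\|f_j\|_1$. Reveal the inputs in $\omega$ one at a time. By independence, the corresponding martingale increment of $m_j$ obeys the same bound, and likewise for $m_k$. Orthogonality of martingale increments and (2) give
$$|\operatorname{Cov}(m_j,m_k)|\le C\|f_j\|_1\|f_k\|_1\sum_x\kappa(c_j,x)\kappa(x,c_k)\le C\kappa_{jk}\|f_j\|_1\|f_k\|_1 .$$
Here $x$ runs over the locations of the inputs, with multiplicity. This proves (18).

Finally, sum (18) over $j\ne k$. Using $2st\le s^2+t^2$ and (2), the total is at most
$$C\sum_j\|f_j\|_1^2\le C\sum_j\|f_j\|_2^2\le C\int f^2dx .$$
The last step holds because the sets $e_j(Q)$ have bounded overlap. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

Given a large $N$, put $m=\lfloor N/(C_1+1)\rfloor$ and $\Lambda=N/m$. Then $\Lambda\in[C_1+1,C_1+2]$. Choose $R$ so that $M$ has volume $m$. Then $R\asymp N^{1/d}$. If $N\ge Ct^d$ with $C$ large, we have $\varepsilon R\ge\max(t,R_0)$. So the construction applies and $\Pi_t\subset V$.

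Label the $N$ points of $\Xi$ in uniformly random order. Properties 1 and 2 are (16) and (17).

For $p\in\Pi_t$, the integrands $f$ and $f-p$ have the same quadrature error. By Proposition 11,
$$\operatorname{Var}I_N(f)\le\frac{Cm}{N^2}\|f-p\|^2_{L^2(\mu)} .$$
Since $m\le N$, this is property 3.

For property 4, change one input, located at $x$. The one or two points attached to it move by at most $C$ in $M$. By Lemma 9(c), every other corrector $Z_k$ moves by at most $C\kappa(c_k,x)$. By (2), the total distance moved is at most $C$ in $M$, hence at most $C/R$ in $M_0$. Thus $I_N(f-p)$ changes by at most
$$CN^{-1-1/d}\|\nabla(f-p)\|_\infty .$$

There are at most $N$ inputs. McDiarmid's inequality [Mc] states that a function of independent variables with coordinate oscillations $b_i$ deviates from its mean by more than $s$ with probability at most $2\exp(-2s^2/\sum b_i^2)$. This gives property 4. ∎

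### Proof of Theorem 2

Give the Poisson points in Lemma 4 independent uniform marks, which are not used in building the skeleton. Take $\Lambda=C_1+1$. At each $a\in\mathcal N$, split the mark into independent uniform variables. Use them to generate the inputs located at $a$, by a fixed measurable sampling rule in the frame at $a$. Conditionally on the skeleton, the inputs then have the law required in Section 4.

The splittings, the forms $\beta_k$, the family $\eta$ and the displacements $v$ are given by explicit formulas, or by limits of iterations started at zero. These operations are measurable and commute with isometries. So $\Xi$ is an equivariant measurable function of the marked Poisson processes. Their joint law is isometry-invariant and mixing under translations, and both properties pass to $\Xi$.

By (16), the conditional mean of $\Xi(f)$ given the skeleton is the constant $\Lambda\int f$. The randomness of the skeleton therefore adds no variance, and Proposition 11 holds unconditionally.

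Let $\mathsf S$ be the Bartlett spectral measure of $\Xi$, defined by $\operatorname{Var}\Xi(f)=\int|\hat f|^2d\mathsf S$. By Plancherel's theorem,
$$\int|\hat f|^2d\mathsf S\le C\int|\hat f|^2d\xi$$
for all Schwartz $f$. Hence $\mathsf S$ has a bounded density. By (17), it vanishes on $\{|\xi|<\varepsilon\}$. Dilating to intensity one completes the proof. ∎

### Proof of Proposition 3

Let $f_0=1$, let $(f_1,\dots,f_n)$ be a smooth embedding of $M_0$ in $\mathbb R^n$, and put $\Phi=(f_0,\dots,f_n)$. For every real $s$,
$$|\Phi(x)-\Phi(y)|\le|\Phi(x)-s\Phi(y)|+C|1-s|\le C'|\Phi(x)-s\Phi(y)|,$$
where the last step uses $f_0=1$. Hence $|\Phi(x)-s\Phi(y)|\ge c\operatorname{dist}(x,y)$.

Put $\gamma(x,y)=\rho(y)-\rho_2(x,y)/\rho(x)$. Then $0\le\gamma(x,y)\le\rho(y)$. Since there are exactly $N$ points,
$$\int\gamma(x,y)\,\mu(dy)=N-(N-1)=1.$$
Expanding the variance in terms of $\rho$ and $\rho_2$ therefore gives
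$$\begin{aligned}
\sum_l\operatorname{Var}J(f_l)
&=\frac12\iint\Big|\frac{\Phi(x)}{\rho(x)}-\frac{\Phi(y)}{\rho(y)}\Big|^2\rho(x)\gamma(x,y)\,\mu(dy)\,\mu(dx)\\
&\ge c\int\frac1{\rho(x)}\int\operatorname{dist}(x,y)^2\,\gamma(x,y)\,\mu(dy)\,\mu(dx).
\end{aligned}$$
Here we may assume that $1/\rho$ is integrable, since otherwise $\operatorname{Var}J(f_0)=\infty$.

Choose $r=c'N^{-1/d}$ so that every ball of radius $r$ has $\mu$-measure at most $1/(8N)$. The $\mu$-average over $x$ of $\int_{B(x,r)}\rho\,d\mu$ is then at most $1/8$. By Markov's inequality, the points $x$ satisfying both
$$\rho(x)\le4N\qquad\text{and}\qquad\int_{B(x,r)}\rho\,d\mu\le\tfrac12$$
have measure at least $1/2$.

For such $x$, the density $\gamma(x,\cdot)$ puts mass at least $1/2$ outside $B(x,r)$. The sum of the variances is thus at least $cr^2/(16N)$, which has order $N^{-1-2/d}$.

For a DPP with Hermitian kernel $K$, we have $\rho_2(x,y)=\rho(x)\rho(y)-|K(x,y)|^2$, so the hypothesis holds. ∎
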